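\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\Pre}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Def}{\mathrm{D}}
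\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\setminus}{\smallsetminus}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{$\AA^{1}$-contractibility and the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the kernel of the Euler characteristic from the Grothendieck ring of varieties, with the affine line $\LL$ inverted, to the Grothendieck ring of motivic spectra.
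Over a perfect field its elements are, up to powers of $\LL$, exactly the differences between smooth affine $\AA^{1}$-contractible hypersurfaces and affine spaces.
In characteristic zero the kernel is nonzero, and there is such a hypersurface over $\QQ$ which is not $\LL$-equivalent to an affine space over any extension field.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cX$ be a smooth $\AA^{1}$-contractible variety of dimension $d$ over a field $F$.
Cohomology theories represented in motivic homotopy theory take the same value on $\cX$ and on $\AA^{d}$.
We ask whether this persists for the universal Euler characteristic, that is, for the class $[\cX]$ in the ring
\[
\MM_{F}:=K_{0}(\Var_{F})[\LL^{-1}],\qquad \LL:=[\AA^{1}].
\]
Varieties with the same class in $\MM_{F}$ are called $\LL$-equivalent \cite{KS}.

If $\cX$ is affine, $d\leq 2$ and $F$ has characteristic zero, then $\cX\cong\AA^{d}$ by \cite{AD}, \cite{CR}.
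The familiar examples in higher dimensions are also $\LL$-equivalent to $\AA^{d}$.
For coprime $a,b\geq 2$ and $n\geq 2$, the Koras-Russell $3$-fold
\[
\{x^{n}z=y^{a}+t^{b}+x\}\subset\AA^{4}
\]
is $\AA^{1}$-contractible \cite{DF}, \cite{HKO}, and cutting it along $x=0$ gives the class $(\LL-1)\LL^{2}+\LL^{2}=\LL^{3}$.
The unipotent quotients of affine spaces in \cite{AD} and the counterexample to cancellation in \cite{OAI} satisfy $[\cX]\LL^{r}=\LL^{d+r}$ for some $r$.
The open subsets of quadrics in \cite{ADF} have class $(\LL^{2n}+\LL^{n})-\LL^{n}$.

Our question is tied to an older one.
In 1964 Grothendieck asked how far the Euler characteristic from varieties to motives is from being bijective \cite{GS}.
The compact objects of the stable motivic homotopy category $\SH(F)$ provide a finer target than motives, even integral ones:
\begin{equation}
\label{eq:chi}
\chi:\MM_{F}\to K_{0}(\SH(F)^{\omega}).
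\end{equation}
For $\cX$ as above, $[\cX]-\LL^{d}$ lies in the kernel of $\chi$.

\begin{question}
\label{q:main}
Is $\chi$ injective?
Is every smooth $\AA^{1}$-contractible variety $\LL$-equivalent to an affine space?
\end{question}

Our first result shows that these two questions are the same, because $\AA^{1}$-contractible varieties account for the whole kernel.

\begin{theorem}
\label{thm:kernel}
Let $F$ be a perfect field and $\alpha\in\MM_{F}$.
Then $\chi(\alpha)=0$ if and only if there exist a smooth affine $\AA^{1}$-contractible hypersurface $\cX\subset\AA^{d+1}$ and an integer $m$ such that:
\[
[\cX]=\LL^{d}+\LL^{m}\alpha.
\]
\end{theorem}

Thus a ring homomorphism out of $\MM_{F}$ factors through the image of $\chi$ precisely when it does not distinguish such hypersurfaces from affine spaces.
Our second result answers Question~\ref{q:main} negatively over every field of characteristic zero.

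\begin{theorem}
\label{thm:example}
There is a polynomial $h\in\QQ[x_{1},\dots,x_{N}]$ such that the hypersurfaces
\begin{equation}
\label{eq:suspensions}
\cX_{r}:=\{u_{1}v_{1}+\dots+u_{r}v_{r}=h(x)\}\subset\AA^{N+2r},\qquad r\geq 0,
\end{equation}
are smooth and $\AA^{1}$-contractible over $\QQ$, and the following hold for every field $F$ of characteristic zero.
\begin{itemize}
\item[(1)] No positive power of $[\cX_{r}]\in\MM_{F}$ belongs to $\ZZ[\LL^{\pm1}]$.
In particular, $\cX_{r}$ is not $\LL$-equivalent to an affine space over $F$.
\item[(2)] The kernel of $\chi:\MM_{F}\to K_{0}(\SH(F)^{\omega})$ is not finitely generated as a $\ZZ[\LL^{\pm1}]$-module.
\end{itemize}
\end{theorem}

Over $\CC$ each $\cX_{r}$ is topologically contractible, hence diffeomorphic to a Euclidean space \cite[\S3]{Zai}.
For $r\geq1$ its automorphism group is infinitely transitive \cite[\S5]{KZ}.
Nevertheless, by (1), no product $\cX_{r}^{j}\times\AA^{n}$ with $j\geq1$ can be cut into finitely many pieces of the form $\GG_{m}^{a}\times\AA^{b}$.
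Nor can $\cX_{r}$ be joined to a point by a chain of Zariski locally trivial affine space bundles.

\begin{remark}
The polynomial $h$ comes from compactness arguments, and we obtain no bound on $N$.
The nonvanishing statements in Theorem~\ref{thm:example} rest on the theory of Hodge atoms in the preprint \cite{KKPY}; the precise input is Theorem~\ref{thm:atoms}.
Theorem~\ref{thm:kernel} does not use this theory.
\end{remark}

\subsection*{Relation to other works}
In characteristic zero, \eqref{eq:chi} is dual to the homomorphism studied by R\"ondigs \cite{Ron16}.
Before inverting $\LL$ it has a kernel, since Borisov showed that $\LL$ is a zero divisor \cite{Bor}.
After inverting $\LL$, the Euler characteristic with values in rational motives still has a kernel, since isogenous abelian varieties need not be $\LL$-equivalent \cite{Efi}.
Those examples are detected by integral Hodge structures, and hence by $\chi$.
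We know of no nonzero element of the kernel of \eqref{eq:chi} in the literature.
The invariant which detects ours is a formal consequence of the work of Katzarkov-Kontsevich-Pantev-Yu \cite{KKPY} and Bittner \cite{Bit}, and we claim no credit for it.

On the geometric side we use the affine modifications of Kaliman-Zaidenberg \cite{KZ}.
Their analysis by homotopy purity is due to Dubouloz-Pauli-{\O}stv{\ae}r \cite[\S2.5]{DPO}, and Proposition~\ref{prop:modification} is a version of their argument.
The passage from stable to unstable contractibility combines an argument of Hoyois-Krishna-{\O}stv{\ae}r \cite[\S4]{HKO} with the geometric suspensions of Asok-Dubouloz-{\O}stv{\ae}r \cite{ADO}.
What we add is a procedure that turns a relation in $K_{0}(\SH(F)^{\omega})$ into a single equation while keeping track of its class in $\MM_{F}$.

\subsection*{Outline}
Section~\ref{sec:background} collects the facts we need about Euler characteristics, affine modifications and atoms.

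Section~\ref{sec:stable} contains the main construction.
An element of the kernel of $\chi$ is first written as the alternating sum of the vertices of a commutative cube of smooth schemes whose total cofiber vanishes.
Two affine modifications and a pencil lower the dimension of such a cube by one.
After repeating this step we are left with a principal divisor $\{g=0\}$ in a smooth affine scheme $\{f_{1}=\dots=f_{e}=0\}$, whose inclusion is a stable equivalence.
The hypersurface
\[
\{y_{1}f_{1}(x)+\dots+y_{e}f_{e}(x)=g(x)\}
\]
is then stably $\AA^{1}$-contractible.
Each step multiplies the class by a signed power of $\LL$.
The section ends with an explicit element of the kernel, coming from a Dolgachev surface.

In Section~\ref{sec:unstable} we add terms $u_{i}v_{i}$ to the equation to obtain $\AA^{1}$-contractibility, and deduce both theorems.
\medskip

Unless stated otherwise, $F$ is a perfect field.
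Objects of $\Sm_{F}$ are smooth separated $F$-schemes of finite type; they may be empty or have components of different dimensions.
We regard $\SH(F)$ as a stable $\infty$-category with unit $\one$, and put $T:=(\PP^{1},\infty)\simeq S^{1}\wedge\GG_{m}$.
For a map $\cZ\to\cY$ in $\Sm_{F}$ we write $C(\cY,\cZ)$ for the cofiber of $\Sigma^{\infty}\cZ_{+}\to\Sigma^{\infty}\cY_{+}$.

\section{Background in Grothendieck rings and $\AA^{1}$-homotopy theory}
\label{sec:background}

\subsection{Euler characteristics}
The ring homomorphism $\chi$ sends the class of $p:\cY\to\Spec(F)$ to $[p_{!}\one]$; see \cite{CD} for the six operations.
In particular, $\chi(\LL)=[T]^{-1}$.
For $\cY\in\Sm_{F}$ with connected components $\cY_{i}$ we use the normalized class:
\[
\cl{\cY}:=\sum_{i}\LL^{-\dim\cY_{i}}[\cY_{i}]\in\MM_{F}.
\]
As $F$ is perfect, these classes generate $\MM_{F}$ over $\ZZ[\LL^{\pm1}]$.
For smooth $\cY$, the object $p_{!}\one$ is the Thom spectrum of the negative tangent bundle.
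Mayer-Vietoris for a finite open cover trivializing this bundle gives:
\begin{equation}
\label{eq:chismooth}
\chi\cl{\cY}=[\Sigma^{\infty}\cY_{+}].
\end{equation}

By an \emph{affine bundle} we mean a Zariski locally trivial bundle of affine spaces.
Normalized classes are multiplicative, and an affine bundle has the same normalized class as its base.
If $\cZ\subset\cY$ is a smooth closed subscheme of pure codimension $c$, then:
\begin{equation}
\label{eq:scissors}
\cl{\cY}=\cl{\cY\setminus\cZ}+\LL^{-c}\cl{\cZ}.
\end{equation}
If an open subscheme $\cU\subset\cY$ and an \'etale map $\cV\to\cY$ form an elementary Nisnevich square, then:
\begin{equation}
\label{eq:nisnevich}
\cl{\cY}-\cl{\cU}-\cl{\cV}+\cl{\cU\times_{\cY}\cV}=0.
\end{equation}
Indeed, \'etale maps preserve dimension, and the two reduced closed complements are isomorphic.

\subsection{Affine modifications}
For a smooth closed subscheme $\cD$ of $\cY\in\Sm_{F}$, homotopy purity identifies $\cY/(\cY\setminus\cD)$ with the Thom space of the normal bundle \cite[Theorem 3.2.23]{MV}.
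The identification is a zigzag which is functorial for maps of smooth pairs $(\cY',\cD')\to(\cY,\cD)$ with $\cD'=\cY'\times_{\cY}\cD$.
In particular, there is an equivalence of functors on the category of smooth $\AA^{1}_{t}$-schemes:
\begin{equation}
\label{eq:purity}
\cY/\{t\neq0\}\simeq T\wedge\{t=0\}_{+}.
\end{equation}

\begin{prop}
\label{prop:modification}
Let $\pi:\cY'\to\cY$ be a map in $\Sm_{F}$, and let $\cD\subset\cY$ be a smooth closed subscheme of pure codimension $c$ with trivial normal bundle.
Assume that:
\begin{itemize}
\item[(1)] the scheme $\cE:=\pi^{-1}(\cD)$ is smooth of pure codimension $c$ in $\cY'$,
\item[(2)] $\cY'\setminus\cE\to\cY\setminus\cD$ is an affine bundle.
\end{itemize}
Then we have:
\[
C(\cY,\cY')\simeq T^{\wedge c}\wedge C(\cD,\cE),
\qquad
\cl{\cY}-\cl{\cY'}=\LL^{-c}(\cl{\cD}-\cl{\cE}).
\]
\end{prop}
\begin{proof}
The pullback of the conormal bundle of $\cD$ surjects onto that of $\cE$, so by (1) they are isomorphic.
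Purity gives a map from the cofiber sequence $(\cY'\setminus\cE)_{+}\to\cY'_{+}\to T^{\wedge c}\wedge\cE_{+}$ to the cofiber sequence $(\cY\setminus\cD)_{+}\to\cY_{+}\to T^{\wedge c}\wedge\cD_{+}$.
By (2) it is an equivalence on the first terms, which proves the first formula.
The second follows from \eqref{eq:scissors}.
\end{proof}

Let $\cZ\subset\cY$ be a closed embedding in $\Sm_{F}$ with ideal sheaf $\mathcal{I}$.
Its deformation space
\[
\Def(\cY,\cZ):=\Spec_{\cY}\bigl(\mathcal{O}_{\cY}[t][\mathcal{I}/t]\bigr)
\]
is the affine modification of $\cY\times\AA^{1}_{t}$ along $\cY\times\{0\}$ with center $\cZ\times\{0\}$.
It is affine over $\cY$ and smooth over $\AA^{1}_{t}$.
Its fiber at $t=0$ is the normal bundle of $\cZ$, and we identify its fiber at $t=1$ with $\cY$.
It is functorial for all maps $\cY\to\cY'$ that carry $\cZ$ into $\cZ'$.
If $\cY$ and $\cZ$ are smooth over a base $\cB$, then $\Def(\cY,\cZ)$ is smooth over $\cB\times\AA^{1}_{t}$ and its formation commutes with base change on $\cB$.

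\begin{corollary}
\label{cor:deformation}
Functorially in the pair $(\cY,\cZ)$, we have:
\[
C(\Def(\cY,\cZ),\cY)\simeq\GG_{m}\wedge C(\cY,\cZ).
\]
Moreover, $\cl{\Def(\cY,\cZ)}-\cl{\cY}=-\LL^{-1}(\cl{\cY}-\cl{\cZ})$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:modification} to $\Def(\cY,\cZ)\to\cY\times\AA^{1}$ and $\cD=\cY\times\{0\}$.
Here $\cE$ is a vector bundle over $\cZ$, so the cofiber of this map is $T\wedge C(\cY,\cZ)$, functorially by \eqref{eq:purity}.
The composite $\cY\to\Def(\cY,\cZ)\to\cY\times\AA^{1}$ is an $\AA^{1}$-weak equivalence.
Hence the cofiber of its first map is the desuspension of the cofiber of its second map.
The formula for the classes is that of Proposition~\ref{prop:modification}.
\end{proof}

\subsection{Cubes of smooth schemes}

\begin{defn}
Let $A$ be a set with $n$ elements.
An \emph{$n$-cube} $\cY_{\bullet}$ consists of $\cY_{I}\in\Sm_{F}$ for $I\subset A$ and strictly compatible maps $\cY_{J}\to\cY_{I}$ for $I\subset J$.
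Its \emph{class} is:
\[
\cl{\cY_{\bullet}}:=\sum_{I\subset A}(-1)^{|I|}\cl{\cY_{I}}.
\]
Its \emph{total cofiber} is the cofiber of $\colim_{I\neq\emptyset}\Sigma^{\infty}(\cY_{I})_{+}\to\Sigma^{\infty}(\cY_{\emptyset})_{+}$.
We call the cube \emph{acyclic} if its total cofiber is zero, and \emph{affine} if every $\cY_{I}$ is affine.
\end{defn}

After choosing a direction, an $n$-cube is a map of $(n-1)$-cubes.
The total cofiber can be computed by taking cofibers in the $n$ directions in any order.

\begin{lemma}
\label{lem:affinecube}
\begin{itemize}
\item[(1)] For every cube $\cY_{\bullet}$ there is an affine cube $\cY'_{\bullet}$ and a map $\cY'_{\bullet}\to\cY_{\bullet}$ consisting of affine bundles.
\item[(2)] For every affine cube $\cZ_{\bullet}$ there is a cube $\cV_{\bullet}$ of affine spaces and a map $\cZ_{\bullet}\to\cV_{\bullet}$ consisting of closed embeddings.
\end{itemize}
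\end{lemma}
\begin{proof}
(1) By the Jouanolou-Thomason lemma \cite[\S4]{Wei}, each $\cY_{I}$ carries a vector bundle torsor $\cW_{I}$ with affine total space.
Let $\cY'_{J}$ be the fiber product over $\cY_{J}$ of the pullbacks of the $\cW_{I}$ for $I\subset J$.
It is a vector bundle torsor over $\cY_{J}$, and it is affine because it is affine over $\cW_{J}$.
The transition maps forget factors.

(2) Choose closed embeddings $\cZ_{I}\subset\AA^{n_{I}}$ and put $\cV_{J}:=\prod_{I\subset J}\AA^{n_{I}}$, with projections as transition maps.
\end{proof}

\subsection{Hodge atoms}
The atoms of a smooth projective complex variety correspond to the generalized eigenspaces of quantum multiplication by the Euler field at a generic Hodge parameter.
We call the dimension of such an eigenspace the \emph{rank} of the atom.
We use only the following properties, established in \cite[\S\S4--5]{KKPY} on the basis of the theorems of Iritani \cite{Iri} and Iritani-Koto \cite{IK}.

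\begin{theorem}
\label{thm:atoms}
Every smooth projective complex variety $\cY$ determines a finite formal sum $\CF(\cY)$ of Hodge atoms, additively in disjoint unions.
Each Hodge atom has a well-defined rank, and:
\begin{itemize}
\item[(1)] $\CF(\mathrm{Bl}_{\cZ}\cY)=\CF(\cY)+(c-1)\CF(\cZ)$ for $\cZ\subset\cY$ smooth and closed of pure codimension $c\geq1$,
\item[(2)] $\CF(\PP(E))=c\cdot\CF(\cY)$ for a vector bundle $E$ of rank $c$ on $\cY$,
\item[(3)] if $\cY$ is connected with nef canonical bundle, then $\CF(\cY)$ is a single atom of rank $\dim H^{*}(\cY,\QQ)$.
\end{itemize}
\end{theorem}

\begin{corollary}
\label{cor:nu}
For each $q\geq1$ there is an additive map $\nu_{q}:\MM_{\CC}\to\ZZ$ such that $\nu_{q}(\LL\alpha)=\nu_{q}(\alpha)$ for all $\alpha$, and $\nu_{q}[\cY]$ is the number of atoms of rank $q$ in $\CF(\cY)$ for $\cY$ smooth and projective.
\end{corollary}
\begin{proof}
By \cite{Bit}, the group $K_{0}(\Var_{\CC})$ is generated by smooth projective varieties, subject to additivity and the relations $[\mathrm{Bl}_{\cZ}\cY]-[\cE]=[\cY]-[\cZ]$, where $\cE$ is the exceptional divisor.
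Parts (1) and (2) show that $\nu_{q}$ respects these relations.
Part (2) also gives $\nu_{q}[\PP^{1}\times\cY]=2\nu_{q}[\cY]$.
Hence $\nu_{q}$ is invariant under multiplication by $\LL$ and extends to $\MM_{\CC}$.
\end{proof}

\section{Euler characteristic calculations and stable $\AA^{1}$-contractibility}
\label{sec:stable}

\subsection{From relations to cubes}
Let $\Pre$ be the stable $\infty$-category of presheaves of spectra on $\Sm_{F}$, with the objectwise smash product.
It is generated by the compact objects $\mathrm{h}(\cY):=\Sigma^{\infty}\Hom(-,\cY)_{+}$.
The category $\SH^{S^{1}}(F)$ of motivic $S^{1}$-spectra is the localization of $\Pre$ which kills the following \emph{elementary} objects:
$\mathrm{h}(\emptyset)$, the cofibers of the maps $\mathrm{h}(\cY\times\AA^{1})\to\mathrm{h}(\cY)$, and the total cofibers of elementary Nisnevich squares.
Let $\tau$ be the cofiber of $\infty:\mathrm{h}(\Spec(F))\to\mathrm{h}(\PP^{1})$.
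Inverting $\tau$ in $\SH^{S^{1}}(F)$ gives $\SH(F)$, and we write $\Phi:\Pre\to\SH(F)$ for the resulting functor.
For compact $P,P'\in\Pre$ we have (see \cite{Rob}, \cite[\S5]{Voe}):
\begin{equation}
\label{eq:SW}
\Hom_{\SH(F)}(\Phi P,\Phi P')=\colim_{n}\Hom_{\SH^{S^{1}}(F)}(\tau^{\wedge n}\wedge P,\tau^{\wedge n}\wedge P').
\end{equation}

\begin{defn}
A \emph{presentation} of $P\in\Pre$ is a sequence $0=P_{0}\to P_{1}\to\dots\to P_{l}=P$ with equivalences $P_{i}/P_{i-1}\simeq\Sigma^{k_{i}}\mathrm{h}(\cY_{i})$, where $k_{i}\in\ZZ$ and $\cY_{i}\in\Sm_{F}$.
Its \emph{class} is $\sum_{i}(-1)^{k_{i}}\cl{\cY_{i}}$.
\end{defn}

We do not assert that the class depends only on $P$.
If $P$ and $P'$ have presentations of classes $\alpha$ and $\alpha'$, then the cofiber of any map $P\to P'$, being an extension of $\Sigma P$ by $P'$, has one of class $\alpha'-\alpha$.
Since $\cl{\PP^{1}}=1+\LL^{-1}$, the object $\tau\wedge P$ has one of class $\LL^{-1}\alpha$.
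The elementary objects have presentations of class zero, by $\cl{\AA^{1}}=1$ and \eqref{eq:nisnevich}.

The next proof follows the standard localization arguments of Neeman \cite{Nee} and Thomason \cite{Tho}.

\begin{lemma}
\label{lem:presentation}
If $\chi(\alpha)=0$, then there is $P\in\Pre$ with $\Phi P\simeq0$ which has a presentation of class $\LL^{-n}\alpha$ for some $n\geq0$.
\end{lemma}
\begin{proof}
Say that $E\in\SH(F)$ \emph{admits the class} $\beta$ if, for some $n\geq0$, there is $P$ with a presentation of class $\LL^{-n}\beta$ and $\Phi P\simeq T^{\wedge n}\wedge E$.
Smashing with $\tau$ shows that $n$ may be increased at will.

We claim that if $E$ and $E'$ admit the classes $\beta$ and $\beta'$, then the cofiber of any $f:E\to E'$ admits the class $\beta'-\beta$.
Choose $P$ and $P'$ for a common $n$.
By \eqref{eq:SW}, after increasing $n$, the map $T^{\wedge n}\wedge f$ comes from a map $P\to LP'$ in $\Pre$, where $L$ is the localization onto $\SH^{S^{1}}(F)$.
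The fiber of $P'\to LP'$ lies in the localizing subcategory generated by the elementary objects.
These are compact, so the fiber is a filtered colimit of objects $Q_{\lambda}$ built from elementary objects by finitely many shifts and cofibers.
Each $Q_{\lambda}$ has a presentation of class zero, and $\Phi Q_{\lambda}\simeq0$.
Now $LP'\simeq\colim_{\lambda}P'/Q_{\lambda}$ and $P$ is compact, so $P\to LP'$ factors through some $P'/Q_{\lambda}$.
The cofiber of $P\to P'/Q_{\lambda}$ has a presentation of class $\LL^{-n}(\beta'-\beta)$, and $\Phi$ sends it to the cofiber of $T^{\wedge n}\wedge f$.
This proves the claim.

It follows that the objects admitting a class form a strictly full triangulated subcategory $\mathbf{T}\subset\SH(F)^{\omega}$, and that the classes admitted by $0$ form a subgroup $J\subset\MM_{F}$.
Applying the claim to an identity map shows that two classes admitted by the same object agree modulo $J$.
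We obtain a homomorphism:
\[
K_{0}(\mathbf{T})\to\MM_{F}/J.
\]
For all $a,k\in\ZZ$, the object $\Sigma^{k}T^{\wedge a}\wedge\Sigma^{\infty}\cY_{+}$ admits the class $(-1)^{k}\LL^{-a}\cl{\cY}$.
These objects generate $\SH(F)^{\omega}$ as a thick subcategory, so every compact object is a direct summand of an object of $\mathbf{T}$.
For such a dense subcategory the map $K_{0}(\mathbf{T})\to K_{0}(\SH(F)^{\omega})$ is injective \cite[\S2]{Tho}.

Write $\alpha$ as a sum of terms $(-1)^{k}\LL^{-a}\cl{\cY}$, and let $E$ be the direct sum of the corresponding objects.
Then $E$ admits the class $\alpha$, and $[E]=\chi(\alpha)=0$ by \eqref{eq:chismooth}.
Hence $[E]=0$ in $K_{0}(\mathbf{T})$, and $\alpha\in J$.
\end{proof}

Next we replace a presentation by a strictly commutative diagram.
For a finite poset $A$ and a functor $\cY:A\to\Sm_{F}$ we set:
\[
R(\cY):=\fib\bigl(\colim_{a\in A}\mathrm{h}(\cY_{a})\to\mathrm{h}(\Spec(F))\bigr),
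\qquad
\rho(\cY):=-1+\sum_{a_{0}<\dots<a_{i}}(-1)^{i}\cl{\cY_{a_{0}}}.
\]

\begin{lemma}
\label{lem:poset}
Suppose $P$ has a presentation of class $\beta$.
For every sufficiently large $m$ there is such a diagram $\cY$ with $R(\cY)\simeq\Sigma^{m}P$ and $\rho(\cY)=(-1)^{m}\beta$.
\end{lemma}
\begin{proof}
The \emph{suspension} of a diagram is obtained by adding two incomparable elements, larger than every element of $A$, both with value $\Spec(F)$.
It replaces $R(\cY)$ by $\Sigma R(\cY)$ and $\rho(\cY)$ by $-\rho(\cY)$.
It therefore suffices to find one value of $m$.

We use induction on the length of the presentation.
For length zero take the one-element diagram $\Spec(F)$.
Otherwise $P$ is the cofiber of a map $\varphi:\Sigma^{k-1}\mathrm{h}(\cW)\to P'$, where $P'$ has a shorter presentation of class $\beta'=\beta-(-1)^{k}\cl{\cW}$.
Choose $\cY:A\to\Sm_{F}$ for $P'$ and some $m$, and put $j:=m+k-1$.

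Let $A_{\cW}$ be the poset of pairs $(a,y)$ with $a\in A$ and $y\in\Hom(\cW,\cY_{a})$, where $(a,y)\leq(a',y')$ if $a\leq a'$ and $y$ maps to $y'$.
Its nerve $|A_{\cW}|$ is the homotopy colimit of the sets $\Hom(\cW,\cY_{a})$.
Thus $R(\cY)(\cW)$ is the reduced suspension spectrum of $|A_{\cW}|$, and $\Sigma^{m}\varphi$ is an element of its $j$-th homotopy group.
Suspending $\cY$ replaces $|A_{\cW}|$ by its unreduced suspension.
After doing so often enough, and increasing $m$ and $j$ accordingly, we have $j\geq1$ and $\Sigma^{m}\varphi$ is represented by a map $S^{j}\to|A_{\cW}|$.

Choose a simplicial approximation of this map on a finite triangulation of $S^{j}$ with face poset $K$.
Sending a simplex to the largest element of its image gives an order preserving map in the same homotopy class:
\[
K\to A_{\cW},\qquad\sigma\mapsto(a_{\sigma},y_{\sigma}).
\]
Extend the orders on $A$ and $K$ to $A':=A\sqcup K\sqcup\{\infty\}$ by declaring $\sigma<\infty$ for all $\sigma\in K$, and $\sigma<a$ whenever $a_{\sigma}\leq a$.
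Extend $\cY$ to $\cY':A'\to\Sm_{F}$ by taking the constant value $\cW$ on $K\sqcup\{\infty\}$, and the map induced by $y_{\sigma}$ for $\sigma<a$.

The nerve of $A'$ is the union of the nerves of $A\sqcup K$ and $K\sqcup\{\infty\}$ along that of $K$.
Moreover, $A$ is cofinal in $A\sqcup K$, because $a_{\sigma}$ is the least element of $A$ above $\sigma$.
Therefore $\colim_{A'}\mathrm{h}(\cY')$ is the pushout of:
\[
\colim_{A}\mathrm{h}(\cY)\longleftarrow|K|_{+}\wedge\mathrm{h}(\cW)\longrightarrow\mathrm{h}(\cW).
\]
So $R(\cY')$ is the cofiber of $\Sigma^{m}\varphi:\Sigma^{j}\mathrm{h}(\cW)\to R(\cY)$, which is $\Sigma^{m}P$.

The chains of $A'$ not contained in $A$ are those whose least element lies in $K\sqcup\{\infty\}$.
Their signed number is the difference of the Euler numbers of $|A'|$ and $|A|$.
This equals $(-1)^{j+1}$, since up to homotopy $|A'|$ is obtained from $|A|$ by attaching a $(j+1)$-cell.
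Hence $\rho(\cY')=(-1)^{m}\beta'+(-1)^{m+k}\cl{\cW}=(-1)^{m}\beta$.
\end{proof}

\begin{prop}
\label{prop:cube}
If $\chi(\alpha)=0$, then there is an acyclic affine cube of class $\LL^{-n}\alpha$ for some $n\geq0$.
\end{prop}
\begin{proof}
Take $P$ as in Lemma~\ref{lem:presentation}, and $\cY:A\to\Sm_{F}$ as in Lemma~\ref{lem:poset} with $m$ odd.
Define a cube on the subsets of $A$ by:
\[
\cZ_{I}:=
\begin{cases}
\Spec(F)&\text{if }I=\emptyset,\\
\cY_{\min I}&\text{if $I$ is a nonempty chain},\\
\emptyset&\text{otherwise}.
\end{cases}
\]
Its class is $-\rho(\cY)=\LL^{-n}\alpha$.
No chain contains a subset which is not a chain, so the colimit over all nonempty $I$ agrees in $\SH(F)$ with the colimit over nonempty chains.
The map $I\mapsto\min I$ from nonempty chains to $A$ is cofinal, because the chains in $\{b\in A\mid b\geq a\}$ form a contractible poset for every $a$.
Thus the total cofiber is $\Sigma\Phi R(\cY)\simeq0$.
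Lemma~\ref{lem:affinecube}(1) makes the cube affine without changing its class or total cofiber.
\end{proof}

\subsection{From cubes to divisors}
The second half of the following proof is a form of the classical Cayley trick, which replaces two equations by the pencil they span.

\begin{prop}
\label{prop:reduction}
Given an acyclic affine $n$-cube of class $\beta$ with $n\geq2$, there is an acyclic affine $(n-1)$-cube of class $-\LL^{-3}\beta$.
When $n=2$, the latter can be chosen to be the inclusion $\{g=0\}\subset\cD$ for a smooth morphism $g:\cD\to\AA^{1}$.
\end{prop}
\begin{proof}
View the cube in the first direction as a map $\cZ_{\bullet}\to\cY_{\bullet}$, and choose $\cZ_{\bullet}\to\cV_{\bullet}$ as in Lemma~\ref{lem:affinecube}(2).
Then $\cZ_{\bullet}\to\cY_{\bullet}\times\cV_{\bullet}$ consists of closed embeddings.
Denoting the deformation parameter by $s$, we obtain an $(n-1)$-cube of affine schemes smooth over $\AA^{1}_{s}$:
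\[
\cC_{\bullet}:=\Def(\cY_{\bullet}\times\cV_{\bullet},\cZ_{\bullet}).
\]
By Corollary~\ref{cor:deformation}, the $n$-cube $\cC_{\bullet}|_{s=1}\to\cC_{\bullet}$ is acyclic of class $-\LL^{-1}\beta$.

In the second direction, $\cC_{\bullet}$ is a map $\cC'_{\bullet}\to\cC''_{\bullet}$ of $(n-2)$-cubes over $\AA^{1}_{s}$.
Choose $\cC'_{\bullet}\to\cV'_{\bullet}$ as before and put:
\[
\cW:=\Def(\cC''_{\bullet}\times\cV'_{\bullet},\cC'_{\bullet}).
\]
This is an $(n-2)$-cube of affine schemes smooth over $\AA^{2}_{s,t}$; from now on we omit its indices.
Set $\cW_{1}:=\{s=1\}$, $\cW_{2}:=\{t=1\}$ and $\cW_{12}:=\cW_{1}\cap\cW_{2}$.
Deformation spaces commute with restriction to $s=1$.
Hence the $n$-cube formed by the square of inclusions
\begin{equation}
\label{eq:square}
\begin{array}{ccc}
\cW_{12}&\longrightarrow&\cW_{1}\\
\downarrow&&\downarrow\\
\cW_{2}&\longrightarrow&\cW
\end{array}
\end{equation}
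arises from the preceding $n$-cube by the same operation, performed in the second direction.
By Corollary~\ref{cor:deformation} it is acyclic of class $\LL^{-2}\beta$.

Now consider the pencil:
\[
\cB:=\{\lambda(s-1)=\mu(t-1)\}\subset\cW\times\PP^{1}_{[\lambda:\mu]}.
\]
It is the blow-up of $\cW$ along $\cW_{12}$, with exceptional divisor $\cW_{12}\times\PP^{1}$.
It is smooth over $\PP^{1}$, with fibers $\cW_{1}$ and $\cW_{2}$ over $[1:0]$ and $[0:1]$.
The complement of these fibers is:
\[
\cB^{\circ}=\{g=0\}\subset\cW\times\GG_{m},\qquad g:=s-1-u(t-1),\quad u:=\mu/\lambda.
\]
The function $g$ is smooth because $(s,t,u)$ is smooth.
We show that $\cB^{\circ}\to\cW\times\GG_{m}$ is the required $(n-1)$-cube.

Put $E:=C(\cW,\cW_{12})$.
The inclusions $\cW_{12}\times\PP^{1}\subset\cB\subset\cW\times\PP^{1}$ give a cofiber sequence:
\[
C(\cB,\cW_{12}\times\PP^{1})\to E\wedge\PP^{1}_{+}\to C(\cW\times\PP^{1},\cB).
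\]
Smooth blow-up squares are cocartesian in $\SH(F)$ \cite[\S3.2]{MV}.
So the first map becomes an equivalence after composing with $E\wedge\PP^{1}_{+}\to E$.
Writing $\widetilde{T}\simeq T$ for the fiber of $\Sigma^{\infty}\PP^{1}_{+}\to\one$, we conclude that the second map restricts to an equivalence:
\begin{equation}
\label{eq:pencil}
E\wedge\widetilde{T}\simeq C(\cW\times\PP^{1},\cB).
\end{equation}
Purity along the two fibers gives a further cofiber sequence:
\begin{equation}
\label{eq:twofibers}
C(\cW\times\GG_{m},\cB^{\circ})\to C(\cW\times\PP^{1},\cB)\to\bigl(C(\cW,\cW_{1})\oplus C(\cW,\cW_{2})\bigr)\wedge T.
\end{equation}
Purity is natural for $\cW_{12}\times\PP^{1}\subset\cB$.
Under \eqref{eq:pencil}, the $i$-th component of the second map in \eqref{eq:twofibers} is therefore the smash product of the canonical map $E\to C(\cW,\cW_{i})$ with the collapse map $\widetilde{T}\to\PP^{1}/\AA^{1}\simeq T$ at the corresponding point.
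These collapse maps are equivalences.
The cofiber of $E\to C(\cW,\cW_{1})\oplus C(\cW,\cW_{2})$ is the total cofiber of the square \eqref{eq:square}.
It follows that $C(\cW\times\GG_{m},\cB^{\circ})$ is the smash product of this total cofiber with $\GG_{m}$.
All the identifications are functorial in the smooth $\AA^{2}_{s,t}$-scheme $\cW$, so the $(n-1)$-cube $\cB^{\circ}\to\cW\times\GG_{m}$ is acyclic.

Finally, at each vertex of $\cW$, formula \eqref{eq:scissors} gives $\cl{\cB}=\cl{\cW}+\LL^{-1}\cl{\cW_{12}}$ and $\cl{\cB^{\circ}}=\cl{\cB}-\LL^{-1}(\cl{\cW_{1}}+\cl{\cW_{2}})$.
Thus:
\[
\cl{\cW\times\GG_{m}}-\cl{\cB^{\circ}}
=
-\LL^{-1}\bigl(\cl{\cW}-\cl{\cW_{1}}-\cl{\cW_{2}}+\cl{\cW_{12}}\bigr).
\]
The alternating sum over the vertices is $-\LL^{-3}\beta$.
\end{proof}

\subsection{Stably $\AA^{1}$-contractible hypersurfaces}

\begin{theorem}
\label{thm:stable}
If $\chi(\alpha)=0$, then there is a smooth affine hypersurface $\cH$ with a rational point such that $\Sigma^{\infty}\cH_{+}\to\one$ is an equivalence and, for some $j\geq0$:
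\[
\cl{\cH}=1+\LL^{-j}\alpha.
\]
\end{theorem}
\begin{proof}
Start with the cube in Proposition~\ref{prop:cube}.
Replacing a cube $\cY_{\bullet}$ by $\emptyset\to\cY_{\bullet}$ raises its dimension by one and preserves its class and total cofiber.
So we may assume that its dimension is even and positive.
An odd number of applications of Proposition~\ref{prop:reduction} gives a smooth affine scheme $\cD$ and a smooth morphism $g:\cD\to\AA^{1}$ with zero fiber $\cZ$ such that, for some $i\geq0$:
\begin{equation}
\label{eq:pair}
C(\cD,\cZ)\simeq0,\qquad\cl{\cD}-\cl{\cZ}=-\LL^{-i}\alpha.
\end{equation}

Embed $\cD$ in some $\AA^{b}$, replace it by the total space of its normal bundle, and pull back $g$.
This preserves \eqref{eq:pair}.
Now $\cD$ has pure dimension $b$, and its tangent bundle is trivial because exact sequences of vector bundles on affine schemes split.
The normal bundle of any closed embedding $\cD\subset\AA^{n}$ is therefore stably trivial.
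After adding coordinates, we may assume that it is trivial and that $\cD$ lies in a coordinate hyperplane.
Put $c:=n-b$.

Choose generators $f_{1},\dots,f_{e}$ of the ideal of $\cD$, extend $g$ to a polynomial on $\AA^{n}$, and define:
\[
\cH:=\{y_{1}f_{1}(x)+\dots+y_{e}f_{e}(x)=g(x)\}\subset\AA^{n}\times\AA^{e}.
\]
Where $x\notin\cD$, some partial derivative of the equation with respect to the $y_{k}$ is nonzero.
Where $x\in\cD$, its differential restricts to $\pm dg\neq0$ on the tangent space of $\cD$.
So $\cH$ is smooth of dimension $n+e-1$.

Over $\AA^{n}\setminus\cD$ the projection $\pi:\cH\to\AA^{n}$ is an affine bundle, trivial on each set $\{f_{k}\neq0\}$.
In particular, $\cH$ has a rational point.
The scheme $\pi^{-1}(\cD)=\cZ\times\AA^{e}$ is smooth of pure codimension $c$ in $\cH$.
Proposition~\ref{prop:modification} and \eqref{eq:pair} now give:
\[
C(\AA^{n},\cH)\simeq T^{\wedge c}\wedge C(\cD,\cZ)\simeq0,
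\qquad
1-\cl{\cH}=-\LL^{-c-i}\alpha.
\qedhere
\]
\end{proof}

\subsection{Dolgachev surfaces}
A Dolgachev surface is a simply connected minimal elliptic surface of Kodaira dimension one with $p_{g}=q=0$; see \cite{BHPV}.
It is projective, its canonical bundle is nef, and its Betti numbers are $1,0,10,0,1$.
By spreading out and specializing we may choose one defined over $\overline{\QQ}\subset\CC$.

\begin{prop}
\label{prop:dolgachev}
There is a Dolgachev surface $\cS$ over a number field $k$ such that the following class lies in the kernel of $\chi$, where $\cS$ and $\Spec(k)$ are regarded as $\QQ$-schemes:
\begin{equation}
\label{eq:alpha}
\alpha_{\cS}:=[\cS]-(1+10\LL+\LL^{2})[\Spec(k)]\in\MM_{\QQ}.
\end{equation}
\end{prop}
\begin{proof}
A complex surface with $p_{g}=q=0$ which is not of general type has $\CH_{0}=\ZZ$ \cite{BKL}.
If in addition its integral cohomology is torsion free, then $\CH_{0}=\ZZ$ over every extension field of $\CC$ \cite{ACP}, \cite{Voi}.
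This applies to a Dolgachev surface.
Its Picard group is also unchanged by field extensions, because $q=0$.
A smooth projective variety whose Chow groups surject onto those over every extension field has an integral motive which is a sum of Tate motives \cite[\S4]{Tot}.
Thus:
\begin{equation}
\label{eq:tate}
M(\cS)\cong\ZZ\oplus\ZZ(1)[2]^{\oplus10}\oplus\ZZ(2)[4].
\end{equation}
This isomorphism involves finitely many cycles and rational equivalences.
By specialization it holds over $\overline{\QQ}$, and hence over a number field $k$, which we take to contain $\sqrt{-1}$.

Write each element of a basis of $\CH_{1}(\cS)\cong\ZZ^{10}$ as a difference of two smooth very ample curves.
Enlarge $k$ so that each of these curves has a rational point and a theta characteristic, and so that $\cS$ has rational points $x\neq x'$ with $x$ on none of the curves.
R\"ondigs \cite{Ron10} proved that a smooth projective curve $\cC$ with a rational point and a theta characteristic splits off its top cell in $\SH(k)$.
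The splitting $T\to\Sigma^{\infty}\cC_{+}$ induces a generator of $\Hom(\ZZ(1)[2],M(\cC))=\CH_{1}(\cC)$.
Together with $x'$, suitable differences of these splittings define a map
\[
f:\one\oplus T^{\oplus10}\to\Sigma^{\infty}(\cS\setminus\{x\})_{+}
\]
whose components give bases of $\CH_{0}(\cS)$ and $\CH_{1}(\cS)$.

The Gysin map $M(\cS)\to\ZZ(2)[4]$ at $x$ is split by the fundamental class of $\cS$.
By \eqref{eq:tate}, its fiber $M(\cS\setminus\{x\})$ is $\ZZ\oplus\ZZ(1)[2]^{\oplus10}$.
Maps between sums of the motives $\ZZ(i)[2i]$ are determined by their effect on Chow groups, so $f$ induces an isomorphism of motives.
Over a field of characteristic zero and finite $2$-cohomological dimension, such as $k$, the functor from compact motivic spectra to motives is conservative \cite{Bac}.
Therefore $f$ is an equivalence.
By purity at $x$, we obtain in $K_{0}(\SH(k)^{\omega})$:
\[
[\Sigma^{\infty}\cS_{+}]=1+10[T]+[T]^{2}.
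\]
The functor $\SH(k)\to\SH(\QQ)$ which regards a smooth $k$-scheme as a $\QQ$-scheme is exact, preserves compact objects, and commutes with $T\wedge-$.
Applying it and using \eqref{eq:chismooth} gives $\chi(\LL^{-2}\alpha_{\cS})=0$.
\end{proof}

\section{Unstable $\AA^{1}$-contractibility}
\label{sec:unstable}

\subsection{The kernel of the Euler characteristic}
The following lemma is a special case of the results in \cite{ADO}.
We include its short proof.

\begin{lemma}
\label{lem:suspension}
Let $\cH=\{h=0\}\subset\AA^{N}$ be a smooth hypersurface pointed by a rational point $x_{0}$, and let $\cH':=\{uv=h\}\subset\AA^{N+2}$ be pointed by $(x_{0},0,0)$.
Then $\cH'$ is smooth, and:
\[
\cH'\sim_{\AA^{1}}T\wedge\cH,
\qquad
\cl{\cH'}-1=\LL^{-1}(\cl{\cH}-1).
\]
\end{lemma}
\begin{proof}
We have $\cH'=\Def(\AA^{N},\cH)$ with parameter $u$.
This gives smoothness and, by Corollary~\ref{cor:deformation}, the formula for the class.
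Let $\ell\cong\AA^{1}_{u}$ be the line $\{x=x_{0},\,v=0\}$ in $\cH'$.
Let $\cU\cong\AA^{N}\times\GG_{m}$ and $\ell^{\circ}\cong\GG_{m}$ be the loci $u\neq0$ in $\cH'$ and $\ell$.
The inclusion $\ell^{\circ}\subset\cU$ is an $\AA^{1}$-weak equivalence, so the first term is contractible in the cofiber sequence of pointed motivic spaces:
\[
\cU/\ell^{\circ}\to\cH'/\ell\to(\cH'/\cU)/(\ell/\ell^{\circ}).
\]
The middle term is equivalent to $\cH'$.
By \eqref{eq:purity}, the last term is the cofiber of the map $T\to T\wedge(\cH\times\AA^{1}_{v})_{+}$ given by the basepoint.
This cofiber is equivalent to $T\wedge\cH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
If $\cX$ is $\AA^{1}$-contractible of dimension $d$, then $\chi\cl{\cX}=1$ by \eqref{eq:chismooth}.
So $[\cX]=\LL^{d}+\LL^{m}\alpha$ implies $\chi(\alpha)=0$.

Conversely, suppose $\chi(\alpha)=0$, and let $\cH$ be the pointed hypersurface in Theorem~\ref{thm:stable}.
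Its reduced suspension spectrum is zero.
The endomorphisms of this spectrum are the colimit over $r$ of the pointed $\AA^{1}$-homotopy classes of self-maps of $T^{\wedge r}\wedge\cH$ \cite[\S5]{Voe}.
Hence the identity of $T^{\wedge r}\wedge\cH$ is null for some $r$, which means that $T^{\wedge r}\wedge\cH$ is $\AA^{1}$-contractible; this is the argument of \cite[\S4]{HKO}.
Applying Lemma~\ref{lem:suspension} $r$ times gives a smooth affine $\AA^{1}$-contractible hypersurface $\cX$ with a rational point and:
\[
\cl{\cX}=1+\LL^{-j-r}\alpha.
\]
It remains to multiply by $\LL^{d}$, where $d=\dim\cX$.
\end{proof}

\subsection{$\AA^{1}$-contractible hypersurfaces which are not $\LL$-equivalent to affine spaces}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Apply the preceding construction over $\QQ$ to the class $\alpha_{\cS}$ in \eqref{eq:alpha}, and let $h$ be the equation of the resulting hypersurface.
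By Lemma~\ref{lem:suspension}, every $\cX_{r}$ in \eqref{eq:suspensions} is smooth and $\AA^{1}$-contractible.
With $d_{r}:=\dim\cX_{r}$ and suitable integers $m_{r}$, we have:
\begin{equation}
\label{eq:classXr}
[\cX_{r}]=\LL^{d_{r}}+\LL^{m_{r}}\alpha_{\cS}.
\end{equation}

Put $n:=[k:\QQ]$, and let $\cS_{1},\dots,\cS_{n}$ be the complex surfaces obtained from the embeddings of $k$ into $\CC$.
In $\MM_{\CC}$ we have:
\[
\alpha_{\cS}=[\cS_{1}]+\dots+[\cS_{n}]-n(1+10\LL+\LL^{2}).
\]
Nefness and Betti numbers do not depend on the embedding.
So a product of $i\geq0$ of these surfaces, with repetitions allowed, has nef canonical bundle and total Betti number $12^{i}$.
By Theorem~\ref{thm:atoms}(3) it has a single atom, of rank $12^{i}$.
Expanding the powers of $\alpha_{\cS}$ and using Corollary~\ref{cor:nu}, we find for $j\geq1$ and $a\in\ZZ$:
\begin{equation}
\label{eq:nuvalues}
\nu_{12^{j}}(\LL^{a}\alpha_{\cS}^{i})=
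\begin{cases}
0&\text{if }0\leq i<j,\\
n^{j}&\text{if }i=j.
\end{cases}
\end{equation}

Now let $F$ be any field of characteristic zero.
An identity in $\MM_{F}$ involves finitely many varieties and morphisms, so it holds over a finitely generated subfield of $F$.
That subfield embeds into $\CC$.

(1) If $[\cX_{r}]^{j}$ belonged to $\ZZ[\LL^{\pm1}]$ in $\MM_{F}$, then the same would hold in $\MM_{\CC}$.
But $\nu_{12^{j}}$ vanishes on $\ZZ[\LL^{\pm1}]$, whereas $\nu_{12^{j}}([\cX_{r}]^{j})=n^{j}$ by \eqref{eq:classXr} and \eqref{eq:nuvalues}.

(2) Since $\cX_{0}$ remains $\AA^{1}$-contractible over $F$, the image of $\alpha_{\cS}$ in $\MM_{F}$ and all its positive powers lie in the kernel of $\chi$.
Suppose $c_{1}\alpha_{\cS}+\dots+c_{j}\alpha_{\cS}^{j}$ is divisible by $\LL-1$ in $\MM_{F}$, where $c_{i}\in\ZZ$.
Passing to $\CC$ and applying $\nu_{12^{j}}$ gives $c_{j}=0$.
Thus the powers of $\alpha_{\cS}$ are linearly independent in the abelian group $\MM_{F}/(\LL-1)$.
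A finitely generated $\ZZ[\LL^{\pm1}]$-submodule of $\MM_{F}$ has an image of finite rank in this group, so the kernel of $\chi$ is not finitely generated.
\end{proof}

Our methods leave the following open.

\begin{question}
What is the least dimension of a smooth $\AA^{1}$-contractible complex variety which is not $\LL$-equivalent to an affine space?
Does such a variety exist over a finite field?
By Theorem~\ref{thm:kernel}, the latter asks whether $\chi$ has a nonzero kernel over that field.
\end{question}

\begin{thebibliography}{99}

\bibitem{AD} A.~Asok and B.~Doran, \emph{On unipotent quotients and some $\AA^{1}$-contractible smooth schemes}, Int. Math. Res. Pap. IMRP (2007).

\bibitem{ADF} A.~Asok, B.~Doran, and J.~Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. IMRN (2017); arXiv:1408.0413.

\bibitem{ADO} A.~Asok, A.~Dubouloz, and P.~A.~{\O}stv{\ae}r, \emph{Geometric models for algebraic suspensions}, Int. Math. Res. Not. IMRN (2023); arXiv:2112.08241.

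\bibitem{ACP} A.~Auel, J.-L.~Colliot-Th\'el\`ene, and R.~Parimala, \emph{Universal unramified cohomology of cubic fourfolds containing a plane}, in Brauer groups and obstruction problems, Progr. Math. 320, Birkh\"auser, 2017.

\bibitem{Bac} T.~Bachmann, \emph{On the conservativity of the functor assigning to a motivic spectrum its motive}, Duke Math. J. 167 (2018).

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters, and A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Bit} F.~Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. 140 (2004).

\bibitem{BKL} S.~Bloch, A.~Kas, and D.~Lieberman, \emph{Zero cycles on surfaces with $p_{g}=0$}, Compositio Math. 33 (1976).

\bibitem{Bor} L.~Borisov, \emph{The class of the affine line is a zero divisor in the Grothendieck ring}, J. Algebraic Geom. 27 (2018).

\bibitem{CR} U.~Choudhury and B.~Roy, \emph{$\AA^{1}$-connected components and characterisation of $\AA^{2}$}, J. Reine Angew. Math. 807 (2024).

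\bibitem{CD} D.-C.~Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem{DF} A.~Dubouloz and J.~Fasel, \emph{Families of $\AA^{1}$-contractible affine threefolds}, Algebr. Geom. 5 (2018).

\bibitem{DPO} A.~Dubouloz, S.~Pauli, and P.~A.~{\O}stv{\ae}r, \emph{$\AA^{1}$-contractibility of affine modifications}, Internat. J. Math. 30 (2019); arXiv:1805.08959.

\bibitem{Efi} A.~Efimov, \emph{Some remarks on L-equivalence of algebraic varieties}, Selecta Math. 24 (2018).

\bibitem{GS} A.~Grothendieck, letter to J.-P.~Serre of 16 August 1964, in Correspondance Grothendieck-Serre, Soc. Math. France, 2001.

\bibitem{HKO} M.~Hoyois, A.~Krishna, and P.~A.~{\O}stv{\ae}r, \emph{$\AA^{1}$-contractibility of Koras-Russell threefolds}, Algebr. Geom. 3 (2016).

\bibitem{Iri} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem{IK} H.~Iritani and Y.~Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

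\bibitem{KZ} S.~Kaliman and M.~Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups 4 (1999).

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, and T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{KS} A.~Kuznetsov and E.~Shinder, \emph{Grothendieck ring of varieties, D- and L-equivalence, and families of quadrics}, Selecta Math. 24 (2018).

\bibitem{MV} F.~Morel and V.~Voevodsky, \emph{$\AA^{1}$-homotopy theory of schemes}, Publ. Math. Inst. Hautes \'Etudes Sci. 90 (1999).

\bibitem{Nee} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem{OAI} OpenAI, \emph{An explicit failure of complex affine-space cancellation}, preprint, 2026, github.com/openai/math.

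\bibitem{Rob} M.~Robalo, \emph{$K$-theory and the bridge from motives to noncommutative motives}, Adv. Math. 269 (2015).

\bibitem{Ron10} O.~R\"ondigs, \emph{Theta characteristics and stable homotopy types of curves}, Q. J. Math. 61 (2010).

\bibitem{Ron16} O.~R\"ondigs, \emph{The Grothendieck ring of varieties and algebraic $K$-theory of spaces}, preprint, 2016.

\bibitem{Tho} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).

\bibitem{Tot} B.~Totaro, \emph{The motive of a classifying space}, Geom. Topol. 20 (2016).

\bibitem{Voe} V.~Voevodsky, \emph{$\AA^{1}$-homotopy theory}, Proceedings of the ICM (Berlin, 1998), Doc. Math., Extra Vol.~I.

\bibitem{Voi} C.~Voisin, \emph{On the universal $\CH_{0}$ group of cubic hypersurfaces}, J. Eur. Math. Soc. 19 (2017).

\bibitem{Wei} C.~Weibel, \emph{Homotopy algebraic $K$-theory}, Contemp. Math. 83 (1989).

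\bibitem{Zai} M.~Zaidenberg, \emph{Exotic algebraic structures on affine spaces}, Algebra i Analiz 11 (1999).

\end{thebibliography}

\end{document}
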